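# The Yang-Mills index between gravitons and small AdS black holes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the large $N$ coefficients $\Omega_q$ of the index of $U(N)$ $\mathcal N=4$ Yang-Mills theory at charge $q=\kappa N$. For every $\kappa$ outside an explicit discrete set, their entropy is $\pi\max_k\sqrt{(k^2+\frac89)(q-2kN)}$, and we obtain an asymptotic formula for $\Omega_q$ itself. The graviton gas loses dominance at $\kappa=34/9$. Infinitely many transitions follow, each adding one giant graviton. As $\kappa\to\infty$ the entropy approaches that of the small BPS black holes in $AdS_5\times S^5$. No saddle point is assumed to contribute. The proof rests on an exact expansion of the index in terms of sheaves on plane curves.

## 1 Introduction

This paper concerns the index of 4d $\mathcal N=4$ Yang-Mills theory with gauge group $U(N)$ [1, 2]. We ask how its coefficients pass from the graviton gas to the BPS black holes of [3]. We use one fugacity, conjugate to $q=2(R_1+R_2+R_3)+3(J_1+J_2)$, and write $Z_N(x)=\sum_q\Omega_qx^q$.

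Choi, Jeong and Kim [4] found a large $N$ saddle point of the matrix model for $Z_N$ near $x=-1$. Its Legendre transform is

$$S_{\rm BH}=\pi\sqrt{\frac{q^3}{27N^2}}\,,\tag{1.1}$$

the entropy of small AdS black holes, which locally are those of Strominger and Vafa [5]. The saddle was extended to black holes of finite size in [6]. Neither work shows that these saddles control $\Omega_q$.

A second approach uses D3-branes. Formula (1.1) was obtained heuristically in [2], by applying a 2d Cardy formula to $k$ giant gravitons and maximizing over $k$. Choi, Kim, Lee and Lee [7] recovered this picture from the giant graviton expansion of [8, 9]; see also [10]. Their work is the closest to ours. It treats $k\sim N$, and assumes that its saddles lie on the contour and that their contributions do not cancel at small charge. To our knowledge, the crossover at $q\sim N$ has been seen only numerically [11, 12, 13].

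We solve the problem at $q\sim N$ without such assumptions. For integers $0\le k\le q/2N$, define

$$S_k=\pi\sqrt{\Big(k^2+\frac89\Big)(q-2kN)}\,,\qquad \kappa_k=\frac32(2k+1)+\frac{41}{18(2k+1)}\,,\tag{1.2}$$

and put $\kappa_{-1}=0$. We prove two statements as $N\to\infty$. First, for any fixed $\kappa$ and all $q\le\kappa N$,

$$\log|\Omega_q|\le\max_kS_k+O(\log N)\,.\tag{1.3}$$

Second, let $q/N\to\kappa$ with $\kappa_{k-1}<\kappa<\kappa_k$. If $k\ge1$, exclude the single value $\kappa=3k+\frac8{9k}$. Then $S_k$ is the largest of the exponents, and

$$\Omega_q=(-1)^q\,C(\kappa)\,N^{(d_k-1)/2}\,e^{S_k}\,(1+o(1))\,,\qquad C(\kappa)\ne0\,,\tag{1.4}$$

where the integer $d_k$ depends only on $k$. The transitions occur at $\kappa=\frac{34}9,\frac{142}{27},\frac{358}{45},\dots$. At large non-exceptional $\kappa$ it follows that

$$\lim_{N\to\infty}\frac{\log|\Omega_q|}{S_{\rm BH}}=1+O(\kappa^{-2})\,.\tag{1.5}$$

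So (1.1) holds for the actual coefficients when $N\to\infty$ is followed by $q/N\to\infty$. The $k^2$ in (1.2) agrees with [2, 7]. The $\frac89$ comes from the gravitons that surround the branes.

The main tool is an identity valid at every $N$,

$$Z_N=Z_\infty\sum_{k\ge0}(-1)^kx^{2k(N+k)}P_k(N;x)\,.\tag{1.6}$$

Here $P_k$ is a polynomial in $N$, built from Euler characteristics on moduli stacks of sheaves on degree $k$ curves in $\mathbb P^2$. These curves are the cross-sections of Mikhailov's giant gravitons [14]. We derive (1.6) from Murthy's expansion [15], using Bousseau's scattering diagram [16] and the K-theoretic wall-crossing formula of [17, 18].

Section 2 rewrites the matrix model in terms of $\mathbb P^2$. Section 3 proves (1.6). Section 4 proves (1.3)–(1.5), and section 5 lists what remains open. Appendix A derives a modular formula used in section 4.

## 2 The matrix model and the projective plane

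The index and its $N=\infty$ limit are [1, 2]

$$Z_N=\int_{U(N)}\!dU\exp\sum_{n\ge1}\frac{a_n}n\,{\rm tr}\,U^n\,{\rm tr}\,U^{-n},\qquad 1-a_n=\frac{(1-x^{2n})^3}{(1-x^{3n})^2},\qquad Z_\infty=\prod_{n\ge1}\frac{(1-x^{3n})^2}{(1-x^{2n})^3}\,.\tag{2.1}$$

Put $t=x^2$ and $c(n)=\frac12(n+1)(n+2)=\chi(\mathbb P^2,\mathcal O(n))$. For every integer $n$ we have $c(n)\ge0$, $c(n)=c(-n-3)$ and $c(n)+c(-n)=n^2+2$. Define

$$\mathcal G(\zeta)=\exp\Big[-\sum_{n\ge1}\frac{\zeta^n}{n(1-a_n)}\Big]=\prod_{j\ge0}\left[\frac{(1-t^j\zeta)(1-t^{j+3}\zeta)}{(1-x^3t^j\zeta)^2}\right]^{c(j)},\qquad \mathcal G_0=\lim_{\zeta\to1}\frac{\mathcal G(\zeta)}{1-\zeta}\,.\tag{2.2}$$

Murthy's theorem [15] (see also [19]), symmetrized with the Cauchy determinant, is the following identity of power series in $x$:

$$\frac{Z_N}{Z_\infty}=\sum_{m\ge0}\frac1{m!^2}\oint\prod_{a=1}^{2m}\frac{dz_a}{2\pi iz_a}\,I(z),\qquad I=\mathcal G_0^{2m}\prod_az_a^{-N\epsilon_a}\prod_{a\ne b}\mathcal G(z_a/z_b)^{\epsilon_a\epsilon_b}\,.\tag{2.3}$$

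Here $m$ variables have $\epsilon_a=+1$ and lie on the unit circle. The other $m$ have $\epsilon_a=-1$ and lie on a slightly smaller circle.

We shall move these contours, and we record their positions by words. A word $W$ is a string of letters $e_n$ (with $\epsilon=+1$) and $f_n$ (with $\epsilon=-1$), where $n\in\mathbb Z$. To its $a$-th letter we attach $z_a=t^{n_a}y_a$. We regard the word as a family of K-theory classes on $\mathbb P^2$,

$$\mathcal F=\sum_a\epsilon_a\,y_a^{-1}\,\mathcal O(-n_a)\,,\qquad\text{of rank } r=\sum_a\epsilon_a\ \text{ and degree } k=-\sum_a\epsilon_an_a\,.$$

A class is called tautological if it is built from the $\chi(\mathcal F(j))$ by sums, products, duals, exterior powers and determinants. Such classes make sense for any family of complexes on $\mathbb P^2$. By Beilinson's resolution of the diagonal, they include

$$\mathsf L=\det\mathcal F|_{\rm pt}=\prod_ay_a^{-\epsilon_a},\qquad \mathsf E_j=\chi(\mathcal F,\mathcal F(j))^\vee=\sum_{a,b}\epsilon_a\epsilon_b\,c(j+n_b-n_a)\frac{y_a}{y_b}\,.\tag{2.4}$$

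We write $\Lambda[\sum m_iv_i]=\prod(1-v_i)^{m_i}$. For a Laurent polynomial $\varphi(y)$ define

$$\langle W,\varphi\rangle=\oint_{|y_1|>|y_2|>\cdots}\prod_a\frac{dy_a}{2\pi iy_a}\;\varphi\;\prod_{a\ne b}\Big(1-\frac{y_a}{y_b}\Big)^{\epsilon_a\epsilon_bc(n_b-n_a)}\,.\tag{2.5}$$

For a word of rank zero, $I$ equals the last product in (2.5) times

$$\Psi=(-1)^kx^{2k(N+k)}\,\mathsf L^{N+k}\,\Phi\,,\qquad \Phi=\prod_{j\ge1}\frac{\Lambda[t^j(\mathsf E_j+\mathsf E_{j-3})]}{\Lambda[x^{2j-1}\mathsf E_{j-2}]^2}\,.\tag{2.6}$$

To see this, take a pair with $n=n_a-n_b\ge0$. In $\mathcal G(z_b/z_a)$, apply $1-v=-v(1-v^{-1})$ to the three kinds of factors in (2.2), for $j\le n-1$, $j\le n-3$ and $j\le n-2$ respectively. Since $c(j)=c(-j-3)$, the resulting factors are those of (2.5) and $\Phi$. The monomial left over is $(-y_a/y_b)^{-n}t^{-n^2}$, because

$$\tbinom{n+2}3+\tbinom n3-2\tbinom{n+1}3=n\,,\qquad \tbinom{n+3}4+\tbinom n4-2\tbinom{n+2}4+\tbinom{n+1}3=n^2\,.$$

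At rank zero, $\sum_{a<b}\epsilon_a\epsilon_b(n_a-n_b)^2=-k^2$. The monomials therefore multiply to $(-1)^kt^{k^2}\mathsf L^k$, which proves (2.6).

Set $\tau(W)=\langle W,\Psi\rangle$ for words of rank zero, expanding $\Psi$ in $x$, and $\tau(W)=0$ for other words. Then (2.3) reads

$$Z_N/Z_\infty=\tau\big(\exp(e_0)\exp(f_0)\big)\,.\tag{2.7}$$

## 3 Giant gravitons

### 3.1 Moving the contours

For $\xi\in\mathbb R$ and $T>0$, put $s_a=n_a+\xi$ and

$$K=-\sum_a\epsilon_as_a\,,\qquad \nu=\frac{\sum_a\epsilon_as_a^2-rT^2}{2K}\,.$$

These depend only on the class $\gamma\in K(\mathbb P^2)$ of the word, and $\nu$ is its tilt slope. The curve $\nu=0$, $K>0$ satisfies $d\xi/dT=-rT/K$. Along it the discriminant $\Delta=K^2-r^2T^2$ is a constant integer, and $K$ does not decrease. The curve is vertical exactly when $r=0$.

We now build the scattering diagram of [16], but in the free algebra over $\mathbb Q$ on our letters, completed by word length. Start with rays $\xi=-n-T$ carrying $\exp(e_n)$ and rays $\xi=-n+T$ carrying $\exp(f_n)$. They first meet at $T=\frac12$.

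Whenever rays meet, multiply the incoming elements in order of increasing $\xi$ just below the point. Factor the product into outgoing elements, one for each value of $r/K$, in order of increasing $\xi$ just above the point. This factorization is unique. Each factor is $\exp(L)$ for a Lie series $L$ whose classes are proportional, and it continues along their common curve.

Modulo long words, a bounded region contains finitely many meetings. The diagram is periodic: shifting $\xi$ by $1$ replaces each $n$ by $n-1$.

For $T\ge\frac12$, every word on a ray satisfies

$$K\ge|r|T\,,\qquad \#\{\text{letters}\}\le2K\,,\qquad s_a\in\begin{cases}[-T,\,T-1]&\epsilon_a=+1\\ [1-T,\,T]&\epsilon_a=-1\,.\end{cases}\tag{3.1}$$

These conditions hold at $T=\frac12$ and survive concatenation at a meeting point. They survive along a ray because $\Delta$ is constant, $K$ does not decrease and $|d\xi/dT|\le1$.

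### 3.2 The rays as moduli stacks

Let $\mathfrak M_\gamma$ be the stack of $\nu$-semistable objects of class $\gamma$ in the tilted heart at $(\xi,T)$. We use three known facts.

**(a)** The stack is smooth with a projective good moduli space, and it is empty if $\Delta<0$. Walls are locally finite. Line bundles and their shifts are stable wherever they lie in the heart. For $r=0$, $k>0$ and large $T$, $\mathfrak M_\gamma$ is the stack of semistable one-dimensional sheaves [20, 21, 22].

**(b)** The walls for a given class are nested semicircles. An object that is semistable with $\nu=0$ at $(\xi,T)$ remains semistable on the semicircle $(\xi'-\xi)^2+T'^2=T^2$, where its slope is $\xi-\xi'$ [20, 21].

**(c)** At a point with $\nu(\gamma)=0$, let $\mathfrak M^\pm$ denote the stacks for $T\pm0$. Non-abelian localization for the Harder–Narasimhan stratification [17, 18] gives, for either sign,

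$$\chi(\mathfrak M_\gamma,\varphi)=\sum\chi\Big(\mathfrak M^\pm_{\gamma_1}\times\dots\times\mathfrak M^\pm_{\gamma_\ell}\,,\ \varphi\prod_{i\ne j}\Lambda[\chi(\mathcal F_j,\mathcal F_i)^\vee]\Big)\,.\tag{3.2}$$

The sum is over $\gamma=\gamma_1+\dots+\gamma_\ell$ with all $\nu(\gamma_i)=0$ and with strictly increasing perturbed slopes. The product is expanded in the scalings of the summands, with the variables $y$ of earlier summands taken larger.

Let $\mathsf C_\gamma$ be the class $\gamma$ part of the element carried by a ray, at a point that is not a meeting point. Put $\mathsf C_\gamma=0$ if there is no such ray. We claim that for tautological $\varphi$,

$$\langle\mathsf C_\gamma,\varphi\rangle=\chi(\mathfrak M_\gamma,\varphi)\,.\tag{3.3}$$

First let $T<\frac12$, and let $E$ be semistable with $\nu=0$. For an integer $j\in(\xi+T,\xi-T+3)$, the object $\mathcal O(j)$ has positive slope and $\mathcal O(j-3)[1]$ has negative slope. Semistability and Serre duality then give $R{\rm Hom}(\mathcal O(j),E)=0$.

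The interval contains two consecutive integers. By Beilinson's theorem, $E$ is therefore a sum of copies of one line bundle or of its shift. So $\mathfrak M_\gamma=BGL_m$ on the initial rays and is empty elsewhere. In this range (3.3) is the Weyl integration formula.

For larger $T$, compare the two sides at a meeting point or a wall. The perturbed slopes at $T\pm0$ are ordered as $\mp r/K$, which is the order of the rays in $\xi$. By (2.5), concatenating words inserts exactly the product in (3.2), with the same expansion. Hence both sides of (3.3) obey the same factorization rule. In a term with $\ell\ge2$, each $\gamma_i$ has smaller discriminant than $\gamma$, since $K_i\ge|r_i|T$ and the $\gamma_i$ are not proportional. Induction on $\Delta$, moving upward along the curve of $\gamma$, proves (3.3).

We also need a consequence of (b). Let $E$ and $E'$ be semistable with $\nu=0$ at $(\xi,T)$ and $(\xi',T)$. If $0<\xi'-\xi<2T$, their semicircles cross, and at the crossing $E'$ has the larger slope. Thus

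$${\rm Ext}^i(E',E)=0\qquad(i\le0)\,.\tag{3.4}$$

### 3.3 The exact expansion

Fix an irrational $\xi_0\in(-1,0)$. Meeting points and vertical rays have rational $\xi$, so they avoid $\xi_0$. Let $X(T)$ be the product, in order of increasing $\xi$, of the elements at height $T$ with $\xi_0<\xi<\xi_0+1$. For small $T$ it is $\exp(e_0)\exp(f_0)$. We show that $\tau(X(T))$ is independent of $T$.

Meetings do not change $X(T)$. When a ray crosses $\xi_0$, the product changes between $\mathsf C\mathsf Y$ and $\mathsf Y\mathsf C'$. Here $\mathsf C$ is the element on that ray, $\mathsf C'$ is $\mathsf C$ with every $n$ lowered by one, and $\mathsf Y$ is the product of the other rays.

Multiply the variables $y_a$ of $\mathsf C$ by $u$, and increase $|u|$ from $1$ to $|t|^{-1}$. This carries the $z$-contour of $\mathsf C\mathsf Y$ to that of $\mathsf Y\mathsf C'$. By (2.6), the only factor of $I$ that can have poles on the way is

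$$\Lambda[xu\,\mathsf E]^{-2}\,,\qquad \mathsf E=\chi(\mathcal F_{\mathsf Y},\mathcal F_{\mathsf C}(-1))^\vee=\sum_{a\in\mathsf C,\,b\in\mathsf Y}\epsilon_a\epsilon_b\,c(n_b-n_a-1)\frac{y_a}{y_b}\,.\tag{3.5}$$

To compute the change in $\tau$, hold $v=xu$ fixed and expand all other factors in $x$. Then subtract the expansions of (3.5) at $v=0$ and $v=\infty$. The change vanishes if (3.5) is a polynomial in $v$.

For $T\le1$, two letters with equal $\epsilon$ have $|s_a-s_b|\le1$ by (3.1). Their rays are less than one unit apart, so $n_b-n_a\in\{-1,0\}$ and $c(n_b-n_a-1)=0$. All coefficients of $\mathsf E$ are then nonpositive, and (3.5) is a polynomial word by word.

For $T>1$, fix the class on each ray. All the expansion coefficients are sums of products of tautological classes, so by (3.3) we may evaluate them on the stacks. Let $F$ be an object on the ray at $\xi_0$, and $F'$ an object on a ray at $\xi'\in(\xi_0,\xi_0+1)$.

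The objects $F'(-3)$, $F(-1)$ and $F'$ have $\nu=0$ at $\xi'-3$, $\xi_0-1$ and $\xi'$. Both gaps lie between $1$ and $2$. By (3.4) and Serre duality, ${\rm Ext}^i(F',F(-1))$ vanishes unless $i=1$. So $-\mathsf E$ is a vector bundle, and (3.5) is again a polynomial.

It remains to control the infinite sums. For $T\le1$ the argument applies separately at each word length, that is, to each term of (2.3). For $T\ge1$, consider a rank zero word of $X(T)$. Let $K_i$, $r_i$ and $\xi_i$ refer to its parts on the different rays, and put $K=\sum K_i$. Then (3.1) gives

$$k=K+\sum_ir_i\xi_i\ \ge\ K-\frac12\sum_i|r_i|\ \ge\ \frac K2\,.$$

By (2.6) its contribution is $O(x^{2k(N+k)})$. So only finitely many words and crossings affect a given order in $x$, over any bounded range of $T$. This proves that $\tau(X(T))$ is constant.

If the word involves a non-vertical ray, then $K\ge2T$ and so $k\ge T$. Such words drop out as $T\to\infty$. For the same reason, the degree $k$ part of a vertical ray does not change above $T=k/2$. Let $D$ be the ordered product of the limiting vertical rays, and $D_k$ its degree $k$ part. We have proved (1.6), with $P_0=1$ and

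$$P_k(N;x)=\langle D_k,\mathsf L^{N+k}\Phi\rangle\,.\tag{3.6}$$

By (3.3), this is a finite sum of Euler characteristics on products of stacks of one-dimensional sheaves. Each $D_k$ is also a finite rational combination of products $L_1\cdots L_\ell$. Here the $L_j$ are Lie monomials of rank zero and degrees $k_j\ge1$, with $\sum k_j=k$.

We shall need one special value:

$$\langle D_k,1\rangle=k\quad(k\ge1)\,,\qquad\text{and only the terms with }\ell=1\text{ contribute.}\tag{3.7}$$

For $\ell\ge2$, scale the variables of $L_1$ by $u\to\infty$. The measure in (2.5) decays as $u^{-k_1(k-k_1)}$, so the integral vanishes. What remains is the sum of $\chi(\mathfrak M_\gamma,\mathcal O)$ over the degree $k$ classes in the window. A sheaf with Euler characteristic $\chi$ lies at $\xi=\chi/k-\frac32$, so there are $k$ such classes.

Each class contributes $1$. Its moduli space is nonempty and irreducible [23]. It has rational singularities, being a reductive quotient of a smooth scheme [24]. It is also unirational: after a twist, its general point is a smooth curve with an effective divisor of degree $n\le k(k-1)/2$, and such pairs form a variety birational to a projective bundle over ${\rm Hilb}^n(\mathbb P^2)$. Hence $H^{>0}(\mathcal O)=0$, and (3.7) follows.

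Low orders of (1.6) can be checked by hand. For $k=1$ the moduli space is $\mathbb P^2$, and for $k=2$ there are two copies of $\mathbb P^5$. At $N=0$, formula (3.6) gives

$$P_1=3-2x+6x^3-10x^4+57x^6+O(x^7)\,,\qquad P_2=2\tbinom75+O(x)\,.$$

Then $1-x^2P_1+x^8P_2=1-3x^2+2x^3-6x^5+10x^6-15x^8+O(x^9)$. This equals $1/Z_\infty$, as $Z_0=1$ requires.

## 4 Small black holes

In this section $k$ is fixed, and $C,c$ denote positive constants that may depend on it. We write $|x|=e^{-\sigma}$ with $\sigma$ small.

### 4.1 Upper bounds

Exchanging two adjacent subwords in (2.5) changes the integral by a residue at which their variables collide. By induction on brackets, a Lie monomial $L_j$ therefore contributes an iterated residue at $y_a=Y_j$, followed by an integral over $Y_j$. We call $L_j$ a cluster.

If the cluster has $l$ letters, the measure has a pole of total order $k_j^2+l$ there, and $l-1$ variables are eliminated. The residue is thus a differential operator in the $\log y_a$ of order at most $k_j^2+1$, with rational coefficients.

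When every cluster is collapsed to a point, each $\mathsf E_n$ equals $-\sum_{j,j'}k_jk_{j'}Y_j/Y_{j'}$. Before differentiation, the integrand of (3.6) is then

$$R(1)^{\sum k_j^2}\prod_{j<j'}J(Y_j/Y_{j'})^{k_jk_{j'}},\qquad R(Y)=\prod_{n\ge1}\frac{(1-x^{2n-1}Y)^2}{(1-x^{2n}Y)^2}\,,\quad J(Y)=\frac{R(Y)R(1/Y)}{(1-Y)(1-1/Y)}\,.\tag{4.1}$$

Take $|Y_j|=e^{-j\sigma/2\ell}$. Every factor in these products has modulus at least $c\sigma$. So differentiation multiplies (4.1) by a polynomial in $N$ with coefficients $O(\sigma^{-C})$. In particular $P_k$ is holomorphic in $|x|<1$, and is a polynomial in $N$ of degree at most $k^2+1$.

Define the major arc by $x=-e^{-\beta}$, with ${\rm Re}\,\beta=\sigma$ and $|{\rm Im}\,\beta|\le100\sigma$. On it, the modular transformations of $\eta$ and $\theta$ give

$$Z_\infty=\frac13\sqrt{\frac\beta\pi}\;e^{\frac{2\pi^2}{9\beta}}\big(1+O(e^{-c/\sigma})\big)\,,\qquad |R(1)|\le Ce^{\frac{\pi^2}4{\rm Re}\frac1\beta}\,,\qquad |J(Y)|\le\sigma^{-C}e^{(\frac{\pi^2}2-\pi|\arg Y|){\rm Re}\frac1\beta}\,,\tag{4.2}$$

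with $|\arg Y|\le\pi$.

Off the major arc we use

$$\log R(Y)=-2\sum_{n\ge1}\frac{Y^n}n\frac{x^n}{1+x^n}\,.$$

For $|Y|\le e^{\sigma/2}$ the $n$-th term is at most $2/(n^2\sigma)$ in modulus, and off the arc the first is at most $0.04/\sigma$. Hence $|\log R|\le[0.04+2(\zeta(2)-1)]/\sigma<1.4/\sigma$.

For $Z_\infty$, the numerator in (2.1) is $O(\sigma^{-1})$ by the pentagonal number theorem. Away from the arcs of the same width around $x=\pm1$, the same term-by-term estimate bounds the logarithm of the denominator by $[0.06+\frac32(\zeta(2)-1)]/\sigma$. On the arc around $x=1$, the modular transformation gives the exponent $\frac{5\pi^2}{36}{\rm Re}\frac1\beta$. Both are below $1.4/\sigma$.

Together these estimates give

$$|Z_\infty P_k|\le\Big(\frac N\sigma\Big)^{C}\times\begin{cases}e^{A_k{\rm Re}(1/\beta)}&\text{on the major arc,}\\ e^{1.4(k^2+1)/\sigma}&\text{elsewhere,}\end{cases}\qquad A_k=\frac{\pi^2}4\Big(k^2+\frac89\Big)\,.\tag{4.3}$$

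Note that $A_k>2(k^2+1)$. Apply Cauchy's inequality at $\sigma=\sqrt{A_k/(q-2kN)}$, or at a small fixed $\sigma$ if that value is too large. The $k$-th term of (1.6) then contributes at most $N^Ce^{S_k}$ to $\Omega_q$. Only $k\le q/2N$ can contribute, so (1.3) is proved.

### 4.2 The limit $x\to-1$

Let $t^u=e^{-2\beta u}$. Appendix A shows that on the major arc

$$\mathcal G(t^u)\mathcal G(t^{-u})=e^{\alpha(\beta)-Bu^2+h(u)}g(u)\,,\qquad B=\frac{\pi^2}{4\beta}-\frac{9\beta}4\,.\tag{4.4}$$

The function $g$ is entire and independent of $\beta$. It is fixed by $g'/g=\pi(u^2+2)\cot\pi u$ and $g\sim u^2$ at the origin. The remainder $h$ is holomorphic and $O(e^{-c/\sigma})$ for $|{\rm Im}\,u|\le\frac\pi4{\rm Re}\frac1\beta+C$.

For real $u$, integration by parts gives

$$|g(u)|=(2\pi)^{-2}\,|2\sin\pi u|^{u^2+2}\exp\Big[-\int_0^u2s\log|2\sin\pi s|\,ds\Big]\,,$$

and the integral vanishes at integer $u$. Counting zeros to fix the sign, we find for integer $n$ and $|{\rm Re}\,v|<1$

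$$g(n+v)=\frac{(-1)^{n(n+1)/2}}{(2\pi)^2}(2\sin\pi v)^{n^2+2}e^{\rho_n(v)}\,,\qquad \rho_n(v)=\int_0^v\pi(2ns+s^2)\cot\pi s\,ds\,.\tag{4.5}$$

Now take a word of $D_k$ with $2m$ letters. Put $y_a=e^{-2\beta v_a}$, $w_a=2\pi iv_a$ and $v=-\sum\epsilon_av_a$, and write $n_{ab}=n_a-n_b$ and $v_{ab}=v_a-v_b$. The constant $\alpha$ cancels against $\mathcal G_0^{2m}$ in (2.3). Dropping $h$, we get

$$I=(-4\beta^2)^{-m}\,e^{-2\beta N(k+v)+B(k+v)^2}\prod_{a<b}g(n_{ab}+v_{ab})^{\epsilon_a\epsilon_b}\,.$$

By (4.5) and $c(n)-c(-n)=3n$, the last product equals

$$(2\pi)^{2m}\,i^{k^2}\,e^{-3\pi ikv+\rho}\prod_{a\ne b}(1-e^{w_a-w_b})^{\epsilon_a\epsilon_bc(n_b-n_a)}\,,\qquad \rho=\sum_{a<b}\epsilon_a\epsilon_b\,\rho_{n_{ab}}(v_{ab})\,.\tag{4.6}$$

So the measure of (2.5) reappears, now in the variables $e^{w_a}$. The function $\rho$ vanishes when the clusters are collapsed, since $\rho_n$ is affine in $n$ and each cluster has rank zero.

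Fix the last cluster by the overall rotation symmetry. If some other cluster is at an angle greater than $\pi/4$ from it, (4.2) suppresses the integrand by $e^{-c/\sigma}$. In the remaining region (4.4) applies. Cauchy's inequality shows that the derivatives of $h$ entering the residues are also $O(e^{-c/\sigma})$.

The limiting integrand decays exponentially in the cluster separations. We may therefore extend the contours to full lines and rotate them until they are parallel to the real $w$-axis. In the $v$-plane, the difference of two cluster positions crosses the real axis at a fixed nonzero point of $(-\frac14,\frac14)$, so no pole is met.

Let $\langle\ ,\ \rangle'$ denote (2.5) in the variables $e^{w_a}$, with the last cluster at $w=0$ and the others integrated over these lines with measure $dw/2\pi i$. The imaginary parts of the lines increase along the word and span less than $2\pi$. Changing the $2m-1$ variables from $y_a$ to $w_a$ makes all $m$-dependent constants cancel. For $k\ge1$ the result is

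$$(-1)^kx^{2k(N+k)}P_k=-\frac{\pi\,i^{k^2+1}}\beta\,e^{Bk^2-2\beta Nk}\Big[e^{B\partial_\lambda^2}Q_k(\lambda)+O(N^Ce^{-c/\sigma})\Big]\,,\tag{4.7}$$

where

$$\lambda=2\beta N-2Bk\,,\qquad Q_k(\lambda)=\big\langle D_k,\,e^{-(\lambda+3\pi ik)v+\rho}\big\rangle'\,.$$

The function $Q_k$ is a polynomial of degree at most $k^2+1$, independent of $N$ and $\beta$.

### 4.3 Absence of cancellations

We now prove that $Q_k$ is not the zero polynomial. Put $\eta=1/2\pi i$. We claim that

$$Q_k(-3\pi ik)=\langle D_k,e^\rho\rangle'\ \in\ k+\eta\,\mathbb Q[\eta]\,.\tag{4.8}$$

Since $\pi$ is transcendental, this number cannot vanish.

In terms of $w=2\pi iv$,

$$\frac{d\rho_n}{dw}=\frac12\big(2n\,\eta w+\eta^2w^2\big)\coth\frac w2\,.\tag{4.9}$$

A term with one cluster is an iterated residue at $w=0$. By (4.9), the Taylor coefficients of $e^\rho-1$ lie in $\eta\mathbb Q[\eta]$. By (3.7), these terms sum to an element of $k+\eta\mathbb Q[\eta]$.

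Consider a term with $\ell\ge2$ clusters, at positions $w_1,\dots,w_{\ell-1}$ and $w_\ell=0$. After the internal residues are taken, its integrand is a finite sum of products

$$p(\eta,\eta w_1,\dots,\eta w_{\ell-1})\;f(e^{w_1},\dots,e^{w_{\ell-1}})\,.$$

Here $p$ is a polynomial and $f$ a rational function, both with rational coefficients. The poles of $f$ lie at $e^{w_j}=e^{w_{j'}}$, and $f$ decays exponentially in the separations.

Choose a polynomial $\tilde p$ that vanishes at $w_1=0$ and satisfies $\tilde p(\eta w_1+1)-\tilde p(\eta w_1)=p$. Shifting the $w_1$-contour by $2\pi i$ gives

$$\int\frac{dw_1}{2\pi i}\,p\,f=-\sum_{j>1}\mathop{\rm Res}_{w_1=w_j}\tilde p\,f\,.$$

The right side has the same form and decay in the remaining variables, so we can repeat the step. At the last step the only pole is at $w=0$, and $\tilde p$ is divisible by $\eta w$. The term therefore lies in $\eta\mathbb Q[\eta]$. This proves (4.8).

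### 4.4 The entropy

The equation $S_k=S_{k+1}$ is solved by $q/N=\kappa_k$, and the $\kappa_k$ increase with $k$. So for $\kappa_{k-1}<\kappa<\kappa_k$, section 4.1 bounds every other term of (1.6) by $e^{S_k-c\sqrt N}$.

For the $k$-th term, use Cauchy's formula on the circle

$$\sigma=\beta_k=\sqrt{\frac{A_k}{q-2kN}}\,.$$

By (4.3), only the major arc matters. There the exponent is $(q-2kN)\beta+A_k/\beta+O(\beta)$. This gives a Gaussian peak of width $O(N^{-3/4})$ at $\beta=\beta_k$.

Let $k\ge1$. At the peak, $\lambda=\lambda_k+O(N^{-1/2})$ with

$$\lambda_k=\frac{2\beta_kNk}{k^2+\frac89}\Big(3k+\frac8{9k}-\frac qN\Big)\,.$$

Unless $\kappa=3k+\frac8{9k}$, this has size $\sqrt N$, and $\lambda$ varies by only $O(N^{1/4})$ across the peak. Also $B/\lambda^2=O(N^{-1/2})$. So the bracket in (4.7) is asymptotic to the leading term of $Q_k(\lambda_k)$, which is nonzero by (4.8). Using (4.2), the Gaussian integral gives

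$$\Omega_q=(-1)^{q+1}\,\frac{i^{k^2+1}\beta_k}{6\sqrt{A_k}}\;Q_k(\lambda_k)\;e^{S_k}\,(1+o(1))\,.\tag{4.10}$$

This is (1.4), with $d_k=\deg Q_k$.

For $k=0$ the same integral involves only $Z_\infty$, and gives $d_0=-1$. For $k=1$ we have $D_1=[f_{n+1},e_n]$ and $Q_1=-\lambda^2/8\pi^2+O(\lambda)$. The first two regimes are therefore

$$\Omega_q\sim(-1)^q\frac{\sqrt2}{18q}\,e^{S_0}\quad\Big(0<\kappa<\tfrac{34}9\Big)\,,\qquad \Omega_q\sim(-1)^{q+1}\frac{\beta_1\lambda_1^2}{8\sqrt{17}\,\pi^3}\,e^{S_1}\quad\Big(\tfrac{34}9<\kappa<\tfrac{142}{27},\ \kappa\ne\tfrac{35}9\Big)\,.$$

Finally, write $k=\kappa/3+\delta$. Then $k^2(\kappa-2k)=\kappa^3/27-\kappa\delta^2-2\delta^3$, and this never exceeds $\kappa^3/27$ for $k\ge0$. Taking the integer $k$ nearest to $\kappa/3$, we obtain

$$\max_k\Big(k^2+\frac89\Big)(\kappa-2k)=\frac{\kappa^3}{27}+O(\kappa)\,.$$

This proves (1.5).

## 5 Conclusion

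We have shown that at charges of order $N$ the unrefined index is governed by a definite number $k$ of giant gravitons, and that this number increases one unit at a time. The small black hole entropy of [4] is the large $k$ limit of this sequence.

The result also shows how the negative specific heat of these black holes arises. Within each step the inverse temperature $\beta_k$ falls as $q$ grows, as in a 2d gas. It jumps upward at each transition, and at large $\kappa$ the jumps outweigh the fall.

Several questions remain. Our constants depend on $k$, so we take $N\to\infty$ before $\kappa\to\infty$. We have not treated $q\sim N^{1+\delta}$ or $q\sim N^2$, although (1.6) is exact there too. At the exceptional values of $\kappa$ we prove only the upper bound. For $k\ge2$ we show $0\le d_k\le k^2+1$ but do not compute $d_k$. The values $d_0=-1$ and $d_1=2$ suggest $d_k=3k-1$, which we leave as a conjecture. We have also not considered unequal charges or the extra spin studied in [4].

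## A The two-body kernel

Formula (4.4) is a case of the modular property of multiple elliptic gamma functions [25]. We derive it directly. Take $\beta>0$, $u=is$ and $\theta=2\beta s\in(0,\pi)$. From (2.2),

$$\log\big[\mathcal G(t^u)\mathcal G(t^{-u})\big]=-\sum_{n\ne0}e^{in\theta}\,\frac{\cosh3n\beta-(-1)^n}{4n\sinh^3n\beta}\,.$$

The terms are the residues at $z=n$ of

$$H(z)=-\frac{2\pi i\,e^{i\theta z}}{e^{2\pi iz}-1}\cdot\frac{\cosh3\beta z-e^{i\pi z}}{4z\sinh^3\beta z}\,.$$

Its integral over large rectangles avoiding the poles tends to zero. So the sum equals minus the residues at $z=i\pi j/\beta$, $j\in\mathbb Z$.

At $z=0$ we use the expansions

$$\frac{\cosh3y}{4\sinh^3y}=\frac1{4y^3}+\frac1y+O(y)\,,\qquad \frac1{4\sinh^3y}=\frac1{4y^3}-\frac1{8y}+O(y)\,.$$

Put $a=\beta s/\pi$, and let $B_2,B_4$ be the Bernoulli polynomials. Up to terms independent of $s$, this pole contributes

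$$\frac{\pi^4}{6\beta^3}\Big[B_4(a)-B_4(a+\tfrac12)\Big]-\frac{2\pi^2}\beta\Big[B_2(a)+\frac18B_2(a+\tfrac12)\Big]=Bs^2+2\pi s-\frac\pi3s^3\,.$$

At the poles with $j>0$, expand $H$ in powers of $e^{i\pi z}$. The zeroth-order terms do not depend on $\beta$, and their $s$-derivative is $2\pi(2-s^2)\sum_{j\ge1}e^{-2\pi js}$. Adding the derivative of $2\pi s-\frac\pi3s^3$ gives $\pi(2-s^2)\coth\pi s$. This is $\partial_s\log g(is)$.

The other terms at $j>0$, and all terms at $j<0$, define $h$. They are bounded by a polynomial in $|u|$ and $1/|\beta|$ times

$$\exp\big[-|j|\big(\pi^2\,{\rm Re}\tfrac1\beta-2\pi|{\rm Im}\,u|\big)\big]\,.$$

Their sum is therefore holomorphic in $(\beta,u)$ for $|{\rm Im}\,u|<\frac\pi2{\rm Re}\frac1\beta$. On the major arc, in the range stated after (4.4) and for $|u|=O(1/\sigma)$ as needed there, it is $O(e^{-c/\sigma})$. Analytic continuation in $\beta$ and $u$ completes the proof.
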